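\documentclass{article}
\usepackage{amsmath}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newenvironment{proof}[1][Proof]{\noindent\textbf{#1.} }{\ \rule{0.5em}{0.5em}\medskip}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Inn}{\mathrm{Inn}}
\newcommand{\cS}{\mathcal{S}}

\begin{document}

\title{Verbal width in finite groups with prescribed composition factors}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
This paper concerns finite and profinite groups with no restriction on the
number of generators. (1) Let $\cS$ be any set of finite simple groups. A
non-trivial word $w$ has bounded width in the finite groups whose composition
factors lie in $\cS$ if and only if $w$ is a law in no member of $\cS$. The
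width is then at most an absolute constant times the largest width of $w$ in a
composition factor. In particular, the non-trivial words of bounded width in
anabelian groups are exactly the laws that force a finite group to be soluble.

(2) We give a necessary and sufficient condition for all subgroups of finite
index in a profinite group to be open, in terms of the abelian quotients of its
open normal subgroups and its permutation action on its non-abelian composition
factors.

Both results use the Classification of finite simple groups.
\end{abstract}

\section{Introduction}

Most known bounds for the width of a word in a finite group either require the
group to be close to simple or depend on the number of its generators. Here we
determine when a bound follows from the composition factors alone.

For a group word $w$ and a group $G$, let $G_{w}$ be the set of all values of
$w^{\pm1}$ in $G$, and put $w(G)=\langle G_{w}\rangle$. The word has
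\emph{width} $m$ in $G$ if $w(G)$ is equal to $G_{w}^{\ast m}$, the set of
products of $m$ elements of $G_{w}$. Given a set $\cS$ of finite simple groups,
which may include groups of prime order, an \emph{$\cS$-group} is a finite
group each of whose composition factors is isomorphic to a member of $\cS$.

\begin{theorem}
\label{main}Let $w$ be a non-trivial word and $\cS$ a set of finite simple
groups. Then $w$ has bounded width in the class of all $\cS$-groups if and only
if $w$ is a law in no member of $\cS$.
\end{theorem}

\begin{theorem}
\label{linear}For some absolute constant $c$ the following holds. If $w$ is a
word and $G$ is a finite group such that $S=S_{w}^{\ast m}$ for every
composition factor $S$ of $G$, then
\[
G=G_{w}^{\ast cm}.
\]
\end{theorem}

These theorems extend to arbitrary finite groups the result of Liebeck and
Shalev \cite{LS} that each word has bounded width in the finite simple groups.
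The closest earlier work is that of Nikolov \cite{N} on \emph{anabelian}
groups, those without abelian composition factors. He proved that the
commutator word and the odd powers have bounded width in this class, that
$x^{30}$ does not, and that every word $w$ has bounded width in the anabelian
groups whose composition factors are all sufficiently large in terms of $w$.
According to \cite{S2} he has also treated the words $x^{2^{n}}$, in
unpublished work. This left open the problem of finding all words of bounded
width in anabelian groups, which is a special case of Theorem \ref{main}:

\begin{corollary}
\label{anab}A non-trivial word $w$ has bounded width in the finite anabelian
groups if and only if every finite group satisfying the law $w=1$ is soluble.
\end{corollary}

This applies, for example, to all Engel words. Theorem \ref{main} also allows
abelian and non-abelian factors to be interleaved in any way. Thus if no
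composition factor of a finite group has exponent dividing $q$, then every
element is a product of a number of $q$th powers that depends only on $q$.

A profinite group is \emph{pro-$\cS$} if all its continuous finite quotients
are $\cS$-groups. Verbal subgroups are always generated algebraically.

\begin{corollary}
\label{prof}Let $w$ be a non-trivial word.

\emph{(i)} The subgroup $w(G)$ is closed in every pro-$\cS$ group $G$ if and
only if $w$ is a law in no member of $\cS$, and in that case $w(G)=G$.

\emph{(ii)} If only finitely many composition factors of a profinite group $G$,
counted with multiplicity, satisfy the law $w=1$, then $w(G)$ is open.
\end{corollary}

One cannot prove Theorem \ref{linear} by lifting an arbitrary solution through
one chief factor after another, because a word that is not a law in $S$ may
vanish on a coset of $S$ in $\Aut(S)$. For instance $x^{8}$ vanishes on
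$M_{10}\setminus\mathrm{Alt}(6)$. We reduce instead to groups with three
generators. Although the class of $\cS$-groups is not usually closed under
taking subgroups, the following theorem makes this possible.

\begin{theorem}
\label{local}Let $X$ be a subset of a finite group $G$. Then there exist
$a,b\in G$ such that every composition factor of $\langle X,a,b\rangle$ is
isomorphic to a composition factor of $G$.
\end{theorem}

The same method applies to subgroups of finite index. A profinite group is
\emph{strongly complete} if all such subgroups are open. Finitely generated
profinite groups have this property \cite{NS1,NS2}, and every strongly complete
group is countably based \cite{SW}. So let $G$ be an infinite countably based
profinite group, and fix a chain
\begin{equation}
G=K_{0}>K_{1}>K_{2}>\cdots\label{chief}
\end{equation}
of open normal subgroups, with trivial intersection, whose factors are chief
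factors of $G$. For a non-abelian finite simple group $S$, let $\Omega(S)$
consist of those minimal normal subgroups of the various groups
$K_{i-1}/K_{i}$ that are isomorphic to $S$. The group $G$ permutes $\Omega(S)$
by conjugation.

\begin{theorem}
\label{strong}The group $G$ is strongly complete if and only if both of the
following hold:

\emph{(a)} $H'H^{p}$ is open for every open normal subgroup $H$ of $G$ and
every prime $p$;

\emph{(b)} for every non-abelian finite simple group $S$ and every
$n\in\mathbb{N}$, some finitely generated subgroup of $G$ has only finitely
many orbits of length at most $n$ on $\Omega(S)$.
\end{theorem}

Smith and Wilson \cite{SW} characterized strong completeness by the openness of
the verbal subgroups belonging to all varieties generated by a finite group.
Segal \cite{S2} showed that (a) suffices for prosoluble groups, and described
anabelian examples, due to Nikolov, that are not strongly complete although
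they have only finitely many open subgroups of each index. Condition (b)
identifies exactly what has to be added to (a) in general.

All the results rely on the Classification of finite simple groups, through the
known theorems listed in Section \ref{resume}. After some elementary lemmas in
Section \ref{lemmas}, we derive Theorem \ref{main} and its corollaries from
Theorem \ref{linear} in Section \ref{deduction}. Section \ref{reductions}
reduces Theorems \ref{linear} and \ref{local} to a statement about a single
chief factor. That statement is proved in Section \ref{semisimple}, together
with a refinement that yields Theorem \ref{strong} in Section \ref{index}.

\subsection*{Notation}

Groups act on the right. We put $x^{y}=y^{-1}xy$, $[x,y]=x^{-1}x^{y}$ and
$[G,y]=\{[x,y]\mid x\in G\}$. The derived group of $G$ is $G'$, and $G^{q}$ is
the subgroup generated algebraically by the $q$th powers. The least number of
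generators of a finite group $G$ is $d(G)$.

The set of products of $n$ elements of $X\subseteq G$ is $X^{\ast n}$. Note
that $G_{w}^{\ast n}$ contains $1$ and is closed under inversion and
conjugation, and that an epimorphism $G\rightarrow Q$ maps it onto
$Q_{w}^{\ast n}$.

A finite group is \emph{semisimple} if it is a direct product of non-abelian
simple groups, and \emph{almost simple} if it lies between $S=\Inn(S)$ and
$\Aut(S)$ for a non-abelian simple group $S$. For a semisimple group
$N=\prod_{\omega\in\Omega}S_{\omega}$, the projection onto $S_{\omega}$ is
written $\pi_{\omega}$, and $N_{\Delta}=\prod_{\delta\in\Delta}S_{\delta}$ for
$\Delta\subseteq\Omega$. If $N$ is normal in $G$ then $G$ acts on $\Omega$ by
the rule $S_{\omega g}=S_{\omega}^{g}$.

\section{Groups with few generators: a r\'{e}sum\'{e}\label{resume}}

\subsection*{Simple and almost simple groups}

\begin{theorem}
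\label{LS}\emph{(\cite{LS}, Theorem 1.6)} For each word $w$ there exists $m(w)$
such that $S=S_{w}^{\ast m(w)}$ for every non-abelian finite simple group $S$
in which $w$ is not a law.
\end{theorem}

Dalla Volta and Lucchini \cite{DL} proved that an almost simple group $A$ with
socle $S$ satisfies $d(A)=\max\{2,d(A/S)\}$. A lemma of Gasch\"{u}tz \cite{Ga}
says that if $A$ is finite and $d\geq d(A)$, then any generating $d$-tuple of a
quotient of $A$ lifts to a generating $d$-tuple of $A$. Applied to
$A=\Inn(S)\langle\alpha_{1},\alpha_{2}\rangle$, these give

\begin{theorem}
\label{DL}Let $S$ be a non-abelian finite simple group and let
$\alpha_{1},\alpha_{2}\in\Aut(S)$. Then there exist
$\beta_{i}\in\Inn(S)\alpha_{i}$ $(i=1,2)$ such that
$\langle\beta_{1},\beta_{2}\rangle\geq\Inn(S)$.
\end{theorem}

In particular $S$ is generated by two elements. An automorphism is determined
by their images, which cannot both be $1$, so
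\begin{equation}
|\Aut(S)|<|S|^{2}.\label{aut}
\end{equation}
We also use the Schreier conjecture, that $\Aut(S)/\Inn(S)$ is soluble.

\subsection*{Generators and commutators}

For a finite group $G$ put
\[
G_{0}=\bigcap\{T\lhd G\mid G/T\text{ is almost simple}\},
\]
with $G_{0}=G$ if there is no such $T$. The following is due to Nikolov and
Segal. Its second part rests on their theorem on products of twisted
commutators in quasisimple groups \cite{NS2}.

\begin{theorem}
\label{NS}\emph{(\cite{NS3}, Theorems 1.1 and 1.2)} There exist functions
$f_{0}$ and $f_{1}$ with the following properties. Let $G$ be a finite group
with $d(G)\leq d$, and let $y_{1},\ldots,y_{r}\in G$.

\emph{(i)} If $G=G_{0}\langle y_{1},\ldots,y_{r}\rangle
=G'\langle y_{1},\ldots,y_{r}\rangle$, then $G$ is generated by $rf_{0}(r,d)$
elements, each of them conjugate to some $y_{i}$.

\emph{(ii)} If $\{y_{1},\ldots,y_{r}\}$ generates $G$ and is closed under
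inversion, then
\[
G'=\big([G,y_{1}]\cdots[G,y_{r}]\big)^{\ast f_{1}(r,d)}.
\]
\end{theorem}

\subsection*{Profinite groups}

We need three further facts.

\begin{itemize}
\item[(P1)] If $G$ is profinite and $w(G)$ is closed, then $w$ has finite width
in $G$ (\cite{S1}, \S4.1).

\item[(P2)] A topologically finitely generated profinite group is strongly
complete \cite{NS1,NS2}.

\item[(P3)] Let $A$ be a finite group, and write $V_{A}(G)$ for the subgroup
generated by the values in $G$ of all laws of $A$. If $G$ is a strongly
complete profinite group then $V_{A}(G)$ is open (\cite{SW}, Theorem 2).
\end{itemize}

\section{Elementary lemmas\label{lemmas}}

The lemmas of this section are standard. All groups in it are finite.

\begin{lemma}
\label{subdirect}Let $D$ be a subgroup of the semisimple group
$\prod_{\omega\in\Omega}S_{\omega}$ such that each $\pi_{\omega}(D)$ is either
$1$ or $S_{\omega}$. Then $D$ is isomorphic to the direct product of some of
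the $S_{\omega}$.
\end{lemma}

\begin{proof}
Choose $\omega\in\Omega$, and let $D_{1}$ be the projection of $D$ to the
product of the other factors. The subgroup $D\cap S_{\omega}$ is normal in
$\pi_{\omega}(D)$, so it is $1$ or $S_{\omega}$. Accordingly $D\cong D_{1}$ or
$D=D_{1}\times S_{\omega}$, and we finish by induction on $|\Omega|$.
\end{proof}

\begin{lemma}
\label{top}The group $G/G_{0}$ has a semisimple normal subgroup with soluble
quotient.
\end{lemma}

\begin{proof}
The group $Q=G/G_{0}$ is a subdirect product of almost simple groups $A_{i}$,
with socles $S_{i}$ say. Put $D=Q\cap\prod S_{i}$. Then $Q/D$ embeds in the
soluble group $\prod A_{i}/S_{i}$. The projection of $D$ to $S_{i}$ is normal
in $A_{i}$, so $D$ is semisimple by Lemma \ref{subdirect}.
\end{proof}

\begin{lemma}
\label{values}Let $w$ be a word.

\emph{(i)} If $T$ is soluble and $w$ is a law in no composition factor of $T$,
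then $T=T_{w}$.

\emph{(ii)} If $D$ is a direct product of groups $S$, each satisfying
$S=S_{w}^{\ast m}$, then $D=D_{w}^{\ast2m}$.
\end{lemma}

\begin{proof}
(i) Let $e_{1},\ldots,e_{k}$ be the exponent sums of the variables in $w$, and
let $e=\sum n_{i}e_{i}$ be their greatest common divisor. Then
$w(x^{n_{1}},\ldots,x^{n_{k}})=x^{e}$, and $w$ is a law in a group of prime
order $p$ exactly when $p\mid e$. Hence $|T|$ is prime to $e$ (if $e=0$ this
means that $T=1$), and every element of $T$ is an $e$th power.

(ii) By inserting trivial values we may write each element of each factor $S$
as $w(\mathbf{x}_{1})w(\mathbf{x}_{2})^{-1}\cdots
w(\mathbf{x}_{2m-1})w(\mathbf{x}_{2m})^{-1}$. These expressions can be combined
coordinatewise.
\end{proof}

\section{Deduction of Theorem \ref{main}\label{deduction}}

Assume Theorem \ref{linear} for the moment, and suppose that $w$ is a law in no
member of $\cS$. By Theorem \ref{LS} and Lemma \ref{values}(i) we have
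$S=S_{w}^{\ast m(w)}$ for each $S\in\cS$. Therefore
\begin{equation}
G=G_{w}^{\ast cm(w)}\label{bound}
\end{equation}
for every $\cS$-group $G$. This is one half of Theorem \ref{main}.

The other half is the next proposition. The construction is Nikolov's
(\cite{N}, Theorem 4; see also \cite{S2}, \S1), adjusted so that only one
simple group occurs as a composition factor. For $S$ of prime order compare
\cite{S1}, Chapter 3.

\begin{proposition}
\label{wide}Let $w$ be a non-trivial word which is a law in the finite simple
group $S$, and let $n\in\mathbb{N}$. Then there is an $\{S\}$-group $G$ with
$w(G)\neq G_{w}^{\ast n}$.
\end{proposition}

\begin{proof}
Let $p$ be a prime dividing $|S|$. Free groups are residually finite
$p$-groups, so $w(P)\neq1$ for some finite $p$-group $P$. Now $P$ embeds in an
iterated regular wreath product of groups of order $p$, and hence in an
iterated regular wreath product $T$ of copies of $S$. Thus $T$ is an
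$\{S\}$-group with $w(T)\neq1$.

Say $w$ has $k$ variables. Let $E$ be the direct product of $r$ copies of $T$,
and let $\mathcal{H}$ be the set of subgroups of $E$ that can be generated by
$kn$ elements. Each $H\in\mathcal{H}$ has at most $|T|^{kn}$ homomorphisms to
$T$, and these separate its elements, so $|H|$ is bounded independently of $r$.
As $|w(E)|\geq2^{r}$, we may choose $r$ so that for every $H\in\mathcal{H}$
there exists $t_{H}\in w(E)\setminus H$.

Let $\Omega$ be the disjoint union of the coset spaces $H\backslash E$ for
$H\in\mathcal{H}$, and let $\omega_{H}$ be the trivial coset in
$H\backslash E$. Put
\[
M=S^{\Omega},\qquad G=M\rtimes E,
\]
where $E$ permutes the coordinates. Then $G$ is an $\{S\}$-group. Fix
$s\in S\setminus\{1\}$, and let $s_{H}\in M$ have entry $s$ at $\omega_{H}$ and
$1$ elsewhere. The element
\[
g=\prod_{H\in\mathcal{H}}[s_{H},t_{H}]
\]
lies in $M\cap w(G)$. Its factors are supported on different orbits, and
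$t_{H}$ moves $\omega_{H}$, so $g(\omega_{H})=s^{-1}$ for every
$H\in\mathcal{H}$.

Suppose that $g\in G_{w}^{\ast n}$. The $kn$ arguments in an expression for $g$
lie in $MH$ for some $H\in\mathcal{H}$, so $g\in w(MH)$. Since $H$ fixes
$\omega_{H}$, the map
\[
MH\rightarrow S,\qquad xh\mapsto x(\omega_{H})\quad(x\in M,\ h\in H)
\]
is a homomorphism. It kills $w(MH)$ but not $g$, a contradiction.
\end{proof}

This proves Theorem \ref{main}. Corollary \ref{anab} follows, because a law of
an insoluble finite group also holds in its non-abelian composition factors.

\medskip

\begin{proof}[Proof of Corollary \ref{prof}]
(i) Suppose that $w$ is a law in no member of $\cS$, and let $G$ be a pro-$\cS$
group. By (\ref{bound}) the compact set $G_{w}^{\ast cm(w)}$ is dense in $G$,
so it is equal to $G$. If on the other hand $w$ is a law in some $S\in\cS$, let
$G$ be the Cartesian product of the groups given by Proposition \ref{wide} for
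$n=1,2,\ldots$. Then $G$ is pro-$\cS$ and $w$ has infinite width in $G$, so
$w(G)$ is not closed, by (P1).

(ii) Choose an open normal subgroup $U$ of $G$ such that $G/U$ has as many
composition factors satisfying $w=1$ as possible. Every open normal subgroup of
$U$ contains one that is normal in $G$, so no continuous finite quotient of $U$
has a composition factor satisfying $w=1$. Hence $U=w(U)\leq w(G)$ by (i).
\end{proof}

\section{Arbitrary finite groups: reductions\label{reductions}}

A subgroup $B$ of $G$ may acquire new composition factors by meeting a
non-abelian chief factor in the wrong way. The following condition prevents
this.

\begin{definition}
Let $N=\prod_{\omega\in\Omega}S_{\omega}$ be a semisimple normal subgroup of a
finite group $G$. A subgroup $B$ of $G$ is \emph{full on} $N$ if, for each
$\omega\in\Omega$, the group of automorphisms induced on $S_{\omega}$ by the
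stabilizer of $\omega$ in $B$ contains $\Inn(S_{\omega})$.
\end{definition}

If $B$ is full on $N$ then so is every subgroup containing $B$. We do not
require $B\cap N$ to be large; it may be trivial. This is why the condition can
be met with two generators, however many orbits there are on $\Omega$.

\begin{lemma}
\label{full}Suppose that $B$ is full on $N$, and let $D$ be a normal subgroup
of $B$ contained in $N$. Then each $\pi_{\omega}(D)$ is $1$ or $S_{\omega}$,
and $D$ is isomorphic to the direct product of some of the $S_{\omega}$.
\end{lemma}

\begin{proof}
If $h\in B$ fixes $\omega$ then $\pi_{\omega}(x^{h})=\pi_{\omega}(x)^{h}$ for
all $x\in N$. Hence $\pi_{\omega}(D)$ is invariant under $\Inn(S_{\omega})$,
which gives the first claim. The second follows from Lemma \ref{subdirect}.
\end{proof}

In Section \ref{semisimple} we shall establish

\begin{proposition}
\label{two}Let $N$ be a semisimple normal subgroup of a finite group $G$, and
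let $a_{1},a_{2}\in G$. Then there exist $b_{i}\in Na_{i}$ $(i=1,2)$ such that
$\langle b_{1},b_{2}\rangle$ is full on $N$.
\end{proposition}

Granting this, we can prove the two remaining theorems about finite groups.

\medskip

\begin{proof}[Proof of Theorem \ref{local}]
Let $\cS$ be the set of composition factors of $G$. We use induction on $|G|$,
and may suppose that $G$ has a minimal normal subgroup $N$. By the inductive
hypothesis there exist $a_{1},a_{2}\in G$ such that
$\langle X,a_{1},a_{2}\rangle N/N$ is an $\cS$-group. For any choice of
$b_{i}\in Na_{i}$, the subgroup $B=\langle X,b_{1},b_{2}\rangle$ has this same
image in $G/N$. So it suffices to make $B\cap N$ an $\cS$-group.

If $N$ is an elementary abelian $p$-group, then $\cS$ contains a group of order
$p$ and any choice will do. Otherwise $N$ is semisimple, and we choose
$b_{1},b_{2}$ as in Proposition \ref{two}. Then $B$ is full on $N$, and Lemma
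\ref{full} applies to $D=B\cap N$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{linear}]
Let $g\in G$. By Theorem \ref{local} there is a subgroup
$B=\langle g,a,b\rangle$ such that $S=S_{w}^{\ast m}$ for every composition
factor $S$ of $B$. It is enough to show that $B=B_{w}^{\ast cm}$.

The word $w$ is a law in no composition factor of $B$. Apply Lemma
\ref{values}(i) to $B/B'$, and Lemma \ref{top} together with both parts of
Lemma \ref{values} to $B/B_{0}$. This gives
\begin{equation}
B=B'\cdot B_{w},\qquad B=B_{0}\cdot B_{w}^{\ast(2m+1)}.\label{tops}
\end{equation}
Put $Y=B_{w}^{\ast3m}$. As $d(B)\leq3$, we can choose $y_{1},y_{2},y_{3}\in Y$
that generate $B$ modulo $B'$, and $y_{4},y_{5},y_{6}\in Y$ that generate $B$
modulo $B_{0}$. By Theorem \ref{NS}(i), $B$ is generated by $6f_{0}(6,3)$
conjugates of these elements. Adjoining their inverses we obtain generators
$z_{1},\ldots,z_{r}\in Y$ forming a set closed under inversion, where
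$r=12f_{0}(6,3)$.

For $x\in B$ we have $[x,z_{i}]=(z_{i}^{-1})^{x}z_{i}\in Y^{\ast2}$. Theorem
\ref{NS}(ii) now shows that $B'\subseteq Y^{\ast2rf_{1}(r,3)}$. With
(\ref{tops}) this gives $B=B_{w}^{\ast cm}$ for
\[
c=6rf_{1}(r,3)+1,
\]
a number independent of $w$, $m$ and $G$.
\end{proof}

\section{Semisimple normal subgroups\label{semisimple}}

In this section $G$ is finite and $N=\prod_{\omega\in\Omega}S_{\omega}$ is a
semisimple normal subgroup of $G$. We adjust elements of $G$ one coordinate at
a time, and then exclude diagonal subgroups. Both devices are familiar from
work on the generation of groups with a unique minimal normal subgroup; see for
example \cite{LM}.

\medskip

\begin{proof}[Proof of Proposition \ref{two}]
Form the directed graph $\Gamma$ with vertex set $\Omega$ and, for each
$\delta\in\Omega$ and $i\in\{1,2\}$, an edge $(\delta,i)$ from $\delta$ to
$\delta a_{i}$. Loops and multiple edges are allowed. We shall label each edge
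$e=(\delta,i)$ with an element $u_{e}\in S_{\delta}$, and put
\[
b_{i}=\Big(\prod_{\delta\in\Omega}u_{(\delta,i)}\Big)a_{i}\qquad(i=1,2).
\]
Whatever the labels, $b_{i}$ acts on $\Omega$ in the same way as $a_{i}$. The
edge $e=(\delta,i)$ carries the isomorphism
\[
\phi_{e}:S_{\delta}\rightarrow S_{\delta a_{i}},\qquad
x\mapsto x^{b_{i}}=(x^{u_{e}})^{a_{i}},
\]
which depends on no label other than $u_{e}$. A closed path based at a vertex
$\omega$ spells an element of $\langle b_{1},b_{2}\rangle$ fixing $\omega$.
This element acts on $S_{\omega}$ as the composite of the maps
$\phi_{e}^{\pm1}$ along the path.

We may therefore label each connected component of $\Gamma$ separately. Let
$\Delta$ be the vertex set of a component, and choose a vertex
$\omega\in\Delta$ and a spanning tree. The component has $2|\Delta|$ edges, of
which $|\Delta|-1$ belong to the tree, so there are two distinct edges
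$e_{1},e_{2}$ outside the tree. Give every other edge of the component the
label $1$.

For $j=1,2$ let $\delta_{j}$ be the initial vertex of $e_{j}$. Consider the
closed path that runs from $\omega$ to $\delta_{j}$ within the tree, traverses
$e_{j}$, and returns to $\omega$ within the tree. It induces on $S_{\omega}$
the automorphism
\[
\beta_{j}:x\mapsto\big((x^{\sigma_{j}})^{u_{e_{j}}}\big)^{\tau_{j}},
\]
where the isomorphisms $\sigma_{j}:S_{\omega}\rightarrow S_{\delta_{j}}$ and
$\tau_{j}:S_{\delta_{j}}\rightarrow S_{\omega}$ depend on neither $u_{e_{1}}$
nor $u_{e_{2}}$. As these two labels vary, $(\beta_{1},\beta_{2})$ runs through
the whole of
\[
\Inn(S_{\omega})\sigma_{1}\tau_{1}\times\Inn(S_{\omega})\sigma_{2}\tau_{2}.
\]
By Theorem \ref{DL} we can choose them so that
$\langle\beta_{1},\beta_{2}\rangle\geq\Inn(S_{\omega})$.

This is the required condition at $\omega$. It follows at every other point of
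$\Delta$ by conjugation, since $\langle b_{1},b_{2}\rangle$ is transitive on
$\Delta$.
\end{proof}

Theorems \ref{main}, \ref{linear} and \ref{local} are now proved. For Theorem
\ref{strong} we also have to know where the simple normal subgroups of $B$ can
lie, and this costs two more generators.

\begin{proposition}
\label{four}Let $X\subseteq G$ and $a_{1},\ldots,a_{4}\in G$. Then there exist
$b_{i}\in Na_{i}$ $(1\leq i\leq4)$ such that the subgroup
$B=\langle X,b_{1},\ldots,b_{4}\rangle$ has the following properties:

\emph{(i)} $B$ is full on $N$;

\emph{(ii)} if $N$ contains a simple normal subgroup of $B$, then $B$ fixes a
point of $\Omega$.
\end{proposition}

\begin{proof}
Choose $b_{1},b_{2}$ by Proposition \ref{two}; this ensures (i). The orbits of
$B$ on $\Omega$ do not depend on the choice of the $b_{i}$. Let $\Delta$ be an
orbit of length $n\geq2$, so that $N_{\Delta}$ is a product of $n$ copies of a
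simple group $S$.

By a \emph{diagonal} of $N_{\Delta}$ we mean a subgroup that projects
isomorphically onto each $S_{\delta}$, $\delta\in\Delta$. There are
$|\Aut(S)|^{n-1}$ diagonals, and each is its own normalizer in $N_{\Delta}$
because $S$ has trivial centre. So for a diagonal $C$ and $i\in\{3,4\}$, the
set
\[
\{u\in N_{\Delta}\mid C^{ua_{i}}=C\}
\]
is either empty or a coset of $C$. The proportion of pairs
$(u_{3},u_{4})\in N_{\Delta}\times N_{\Delta}$ for which $u_{3}a_{3}$ and
$u_{4}a_{4}$ normalize a common diagonal is therefore at most
\[
|\Aut(S)|^{n-1}|S|^{-2(n-1)},
\]
and this is less than $1$ by (\ref{aut}). For each such orbit choose a pair
for which there is no common diagonal, and for $i=3,4$ let $b_{i}$ be $a_{i}$
multiplied on the left by all the chosen $u_{i}$. The factors belonging to
other orbits centralize $N_{\Delta}$. Hence $B$ normalizes no diagonal of
$N_{\Delta}$, for any orbit $\Delta$ of length at least $2$.

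Now let $D\leq N$ be a simple normal subgroup of $B$. Choose $\omega$ with
$\pi_{\omega}(D)\neq1$ and let $\Delta$ be its orbit. Then
$\pi_{\delta}(D)\neq1$ for each $\delta\in\Delta$, so by Lemma \ref{full}
$\pi_{\delta}$ maps $D$ isomorphically onto $S_{\delta}$. The projection of $D$
to $N_{\Delta}$ is thus a diagonal normalized by $B$, and it follows that
$\Delta=\{\omega\}$.
\end{proof}

\section{Subgroups of finite index\label{index}}

We turn to Theorem \ref{strong}. Now $G$ is a profinite group with the chief
series (\ref{chief}), whose terms form a base for the neighbourhoods of $1$. A
member of $\Omega(S)$ has \emph{level} $i$ if it lies in $K_{i-1}/K_{i}$. Each
level is finite and invariant under $G$.

\subsection*{Necessity}

Suppose that $G$ is strongly complete. Then so is each open normal subgroup
$H$, and (a) follows from (P3) applied to $H$, with $A$ of order $p$.

Given $S$ and $n$, put $A=\Aut(S)\wr\mathrm{Sym}(n)$. By (P3) there exists $j$
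with $K_{j}\leq V_{A}(G)$. We construct $h\in K_{j}$ that centralizes no member
of $\Omega(S)$ of level greater than $j$.

Put $h_{j}=1$, and suppose that $h_{i-1}$ has been defined for some $i>j$. If
level $i$ is empty put $h_{i}=h_{i-1}$. Otherwise put $h_{i}=uh_{i-1}$, where
$u\in K_{i-1}$ is chosen so that its image in $K_{i-1}/K_{i}$ has non-trivial
components in precisely those simple factors that are centralized by
$h_{i-1}$. On such a factor $h_{i}$ induces a non-trivial inner automorphism,
while on any other factor conjugation by $h_{i}$ agrees with conjugation by
$h_{i-1}$. So $h_{i}$ centralizes no factor of level $i$. The sequence
$(h_{i})$ converges to an element $h\in K_{j}$ with $h\in K_{i}h_{i}$ for all
$i$, and $h$ has the required property.

Since $h\in V_{A}(G)$, we have $h\in V_{A}(L)$ for some finitely generated
abstract subgroup $L$ of $G$. Let $\Delta$ be an orbit of $L$ on $\Omega(S)$ of
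length at most $n$. The automorphism group of the product of the members of
$\Delta$ embeds in $A$, so $V_{A}(L)$ centralizes this product. Hence $\Delta$
has level at most $j$. There are only finitely many such orbits, which proves
(b).

\subsection*{Sufficiency}

Assume (a) and (b), and suppose that $G$ is not strongly complete. Then $G$ has
a normal subgroup $M$ of finite index that is not closed. Its closure $H$ is an
open normal subgroup of $G$, and $H/M$ has a simple quotient $S$. We obtain an
epimorphism
\[
\theta:H\rightarrow S
\]
with dense kernel, so $\theta$ maps every open subgroup of $H$ onto $S$. By (a)
the group $S$ is non-abelian.

Let $L$ be the subgroup provided by (b) for $S$ and $n=|G:H|$. Passing to a
dense subgroup does not alter the orbits, so we may take $L$ to be finitely
generated as an abstract group. Then $L\cap H$ is finitely generated, and each
point of $\Omega(S)$ fixed by $L\cap H$ lies in an $L$-orbit of length at most
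$n$. So we can choose $j$ such that $K_{j}\leq H$ and
\begin{equation}
L\cap H\text{ fixes no point of }\Omega(S)\text{ of level greater than }j.
\label{nofix}
\end{equation}
Let $X$ be a finite subset of $H$ that contains generators for $L\cap H$ and
satisfies $\theta(X\cap K_{j})=S$.

We define quadruples $\mathbf{b}^{(i)}$ of elements of $K_{j}$ for $i\geq j$,
starting from $\mathbf{b}^{(j)}=(1,1,1,1)$. If $K_{i-1}/K_{i}$ is abelian put
$\mathbf{b}^{(i)}=\mathbf{b}^{(i-1)}$. Otherwise apply Proposition \ref{four}
in $G/K_{i}$, with $N=K_{i-1}/K_{i}$, to the images of $X$ and
$\mathbf{b}^{(i-1)}$, and let $\mathbf{b}^{(i)}$ be a lift of the resulting
quadruple. As $\mathbf{b}^{(i)}\equiv\mathbf{b}^{(i-1)}$ modulo $K_{i-1}$, the
sequence has a limit $\mathbf{b}$, congruent to $\mathbf{b}^{(i)}$ modulo
$K_{i}$ for each $i$. Let $B\leq H$ be the closed subgroup generated by $X$ and
the entries of $\mathbf{b}$.

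By (P2) the kernel of $\theta|_{B}$ is open in $B$. Since
$\theta(B\cap K_{j})=S$ and $S$ is simple, there exists $i>j$ such that
\[
\theta(B\cap K_{i-1})=S,\qquad\theta(B\cap K_{i})=1.
\]
Put $\overline{B}=BK_{i}/K_{i}$, $N=K_{i-1}/K_{i}$ and $E=\overline{B}\cap N$.
Then $\theta$ induces a homomorphism
$\overline{\theta}:\overline{B}\rightarrow S$ with $\overline{\theta}(E)=S$. In
particular $N$ is non-abelian, so $\overline{B}$ has both of the properties in
Proposition \ref{four}.

By Lemma \ref{full}, $E$ is a direct product of groups isomorphic to the simple
factors of $N$. As $E$ maps onto $S$, these factors are isomorphic to $S$, and
$E\cap\ker\overline{\theta}$ is the product of all but one of the simple
factors of $E$. The remaining one is normal in $\overline{B}$, because $E$ and
$\ker\overline{\theta}$ are. By Proposition \ref{four}(ii), $B$ fixes a point
of $\Omega(S)$ of level $i$. Since $L\cap H\leq B$, this contradicts
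(\ref{nofix}), and the proof of Theorem \ref{strong} is complete.

\subsection*{Power subgroups}

Segal (\cite{S2}, Question 1) asks whether $G^{q}$ is open for every
$q\in\mathbb{N}$ whenever $G$ is strongly complete, and shows that this is so
for anabelian $G$. We do not settle the question in general, but the results
above answer it for a larger class.

Suppose that, for each prime $p$, the profinite group $G$ has only finitely
many composition factors of order $p$. By Corollary \ref{prof}(ii), $H^{q}$ is
open for every open normal subgroup $H$ and every prime power $q$. Thus (a) is
automatic, and for countably based groups of this kind strong completeness is
equivalent to (b) alone. Moreover a reduction due to Wilson (\cite{S2}, \S3)
states that if $G$ is strongly complete and all these subgroups $H^{q}$ are
open, then $G^{q}$ is open for every $q\in\mathbb{N}$. So for such groups the
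answer is positive.

\end{document}
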